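# MOSAIC: Agnostic Learning of Halfspaces under Every Distribution in Time $2^{\tilde O(\sqrt n)}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Linear classifiers are among the most widely used tools in statistics and machine learning. Matching the accuracy of the best one is nevertheless computationally demanding when nothing is assumed about the data. The fastest earlier method takes time $2^{O(n/\log\log n)}$ in dimension $n$ and requires binary covariates. We introduce a method called Mixtures Of States for Agnostic Improper Classification (MOSAIC). For every fixed $\varepsilon$ and $k$, and every distribution on $\mathbb R^n\times\{\pm1\}$, it comes within $\varepsilon$ of the error of the best Boolean function of $k$ halfspaces in time $2^{\sqrt n(\log n)^{O(1)}}$. No margin condition or bound on the weights is needed. The method lists reweightings of the sample without looking at the labels. For any given halfspace, the sample is close to a mixture of listed reweightings on which that halfspace has a polynomial approximation of degree $O(\sqrt n)$.

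## 1 Introduction

A linear rule is rarely an exact description of the data to which it is applied. Labels may be corrupted, the true boundary may be curved, and the covariates may be discrete or spread over many scales. The agnostic model [13] allows all of these possibilities. It asks for a classifier whose error exceeds that of the best halfspace by at most $\varepsilon$. A sample of size $O(n/\varepsilon^2)$ suffices, but for fixed $\varepsilon$ exhaustive search over that sample takes time $2^{O(n)}$.

Polynomial time is ruled out under complexity assumptions [6, 17], and faster algorithms have mostly required additional structure. Kalai, Klivans, Mansour and Servedio [12] use polynomial regression under well-behaved covariate distributions. Diakonikolas, Kane and Ren [7] treat disjunctions. For noiseless labels, Alman, Patel and Servedio [1] learn functions of $k$ halfspaces in time $2^{\sqrt n(\log n)^{O(k)}}$, and Lu [15] obtains $2^{O(\sqrt n)}$ for intersections of two. This leads us to ask:

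*Can the square-root exponent be attained when the covariates and the labels are both arbitrary?*

We show that it can. The closest earlier result is due to Esfandiari and Hajiaghayi [10], who obtain agnostic learning on the Boolean cube in time $2^{O(n/\log\log n)}$. Their theorem also covers very small $\varepsilon$ and a growing number of halfspaces, which ours does not. For real covariates we know of no published $2^{o(n)}$ bound, even for one halfspace.

Our proof combines several existing techniques. The reweightings come from a discrete form of Eldan's stochastic localization [9, 5], which Jiang, Lee and Vempala [11] used to prove central limit theorems for inner products of log-concave vectors. Reweightings of cost about $\sqrt n$ appear in the work of Barak, Kothari and Steurer [2]. As in [1], we use the Forster transform [8] and guess a Gaussian vector correlated with the unknown normal. The final regression is that of [12].

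The argument of [1] finds one small region on which the target is nearly constant. With arbitrary labels, such a region may carry no information about the target, so we must cover nearly the whole sample evenly. The resulting method:

1. Attains error $\mathrm{opt}+\varepsilon$ under every distribution on $\mathbb R^n\times\{\pm1\}$.
2. Runs in time $2^{\tilde O(\sqrt n)}$, with no dependence on margins or weights.
3. Applies to every Boolean function of a fixed number of halfspaces.

Section 2 describes the method. Section 3 states its guarantees, Section 4 gives two applications, and Section 5 lists open questions. The proofs are in the Appendix.

## 2 MOSAIC Method

Let $(x,y)$ have an arbitrary law on $\mathbb R^n\times\{\pm1\}$. Let $\mathcal C_k$ be the class of Boolean functions of $k$ halfspaces, and put $\mathrm{opt}=\inf_{f\in\mathcal C_k}\mathbb P(f(x)\ne y)$.

Throughout, $\varepsilon\in(0,1/4)$ and $k$ are fixed, and all constants may depend on them. We take $n$ large, padding with zeros if necessary. The notation $\tilde O$ hides powers of $\log n$. A number is *moderate* if it lies between $(\log n)^{-O(1)}$ and $1/\log n$.

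Fix points $x_1,\dots,x_N$ with $N\le 2^n$. We append a constant coordinate and still call the dimension $n$. On these points every halfspace then equals $\operatorname{sign}t$, where $t=\langle w,x\rangle$ never vanishes.

A *state* is a probability distribution $\nu$ on the points, together with a positive rescaling of each point. Rescaling changes $t$ but not its sign. We write $\nu(f)$ for expectation under $\nu$. A state is *resolved* for $w$ if $\operatorname{sign}t$ is constant outside a set of $\nu$-mass $\varepsilon$, or if
$$\nu\Big\{|t|\le\tfrac\varepsilon4\,\nu(t^2)^{1/2}\Big\}\le\varepsilon .$$
The *core* of $\nu$ is the set of points in its support with $x^\top\nu(xx^\top)^{+}x\le n/\varepsilon$. It has mass at least $1-\varepsilon$, and on it $t^2\le (n/\varepsilon)\nu(t^2)$. Hence a polynomial of degree $D=O(\sqrt n)$ approximates $\operatorname{sign}t$ on the core of a resolved state. The method has two steps.

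**Step 1 [Decomposition]:** List states such that, for any given $w$, the empirical distribution is close to a mixture of listed states resolved for $w$.

**Step 2 [Regression]:** Fit the labels by a sum of low-degree polynomials, each multiplied by the density of a listed state.

> **Algorithm 1: MOSAIC**
>
> **Input:** $N/2$ labelled examples, $N/2-1$ unlabelled examples and a query point.
>
> 1. Put the $N$ points in random order, and let $\mu$ be uniform on them.
> 2. Apply the procedure of Theorem 4 to $\mu$, then to each listed state, and so on for $k$ levels. This gives chains of states $(\nu_1,\dots,\nu_k)$.
> 3. Let $\mathcal F$ be spanned by the functions $(\nu_k/\mu)\prod_{i\le k}\mathbf 1_{\mathrm{core}(\nu_i)}M_i$. Here $M_i$ is a monomial of degree at most $D$ in the point as rescaled by $\nu_i$.
> 4. Find $f\in\mathcal F$ minimizing the mean of $|f(x)-y|$ on the labelled examples, to within $\varepsilon$.
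> 5. Choose the threshold $s$ with least training error, and return $\operatorname{sign}(f-s)$ at the query.

**Remark 1.** Running time counts operations on real numbers, and spectral decompositions count as polynomial time. The classifier consists of the stored examples and the random choices of Algorithm 1, so it need not belong to $\mathcal C_k$.

## 3 Statistical and Computational Properties

### 3.1 Preliminaries

**Definition 1.** A *menu* is a randomized algorithm that maps a state $\mu$ to a list of $2^{\tilde O(\sqrt n)}$ states in time $\mathrm{poly}(N)2^{\tilde O(\sqrt n)}$. It does not see $w$. A *mixture* assigns weights $p_\nu\ge0$, of total at most one, to the listed states. The weights may depend on $w$ and on the algorithm's randomness. The *error* of the mixture is $\mathbb E\|\mu-\sum_\nu p_\nu\nu\|_1$.

We always include the input state in the list. A composition of polylogarithmically many menus is a menu, and errors add under composition. We use the following facts.

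**(F1)** [8, Proposition 7.1]. Given a multiset of nonzero vectors in $\mathbb R^n$, a randomized polynomial-time algorithm finds a subspace of dimension $d\ge1$ containing at least a $d/n$ fraction of them, and an isomorphism $A$ from it to $\mathbb R^d$. Over these points, the second moment matrix of $Ax/|Ax|$ has eigenvalues in $[1/(2d),3/(2d)]$. Success can be checked, so repetition makes the failure probability negligible.

**(F2)** [18]. For symmetric $d\times d$ matrices $A_i$ and independent standard Gaussians $g_i$, we have $\|\sum g_iA_i\|\le C\sqrt{\|\sum A_i^2\|\log(2d)}$ with probability at least $1/2$.

**(F3)** ([4] and the Doob decomposition). If $f_i$ is a nonnegative supermartingale and the $c_i\in[-1,1]$ are predictable, then $\mathbb P(\sup_l|\sum_{i\le l}c_i\Delta f_i|>b)\le Cf_0/b$.

**(F4)** (Monotonicity of relative entropy [14]). For $A,B\succeq0$ and $0\preceq M\preceq I$,
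$$\mathsf D(A\|B):=\operatorname{tr}(A\log A-A\log B-A+B)\ge\big(\sqrt{\operatorname{tr}MA}-\sqrt{\operatorname{tr}MB}\big)^2 .$$

**(F5)** If $\mathrm{KL}(P\|Q)\le b$, then $P(\log\frac{dP}{dQ}>B)\le(b+1)/B$ by Markov's inequality. Hence an event of $P$-probability $p$ has $Q$-probability at least $(p/2)e^{-2(b+1)/p}$.

### 3.2 Analysis at a single scale

**Theorem 1.** *For every moderate $\eta$ there is a menu with the following property. For every $\mu$ and $w$ there is a mixture of error at most $\eta$, all of whose states are resolved or satisfy $\operatorname{Var}_\nu t\le\frac12\operatorname{Var}_\mu t$. The points are not rescaled.*

The proof tilts $\mu$ back and forth in the direction $w$. If the mean and variance of $t$ respond as they would for a Gaussian variable, then $t$ is nearly Gaussian and the state is resolved. Otherwise they fluctuate, and the variance eventually falls.

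### 3.3 Analysis across arbitrarily many scales

Theorem 1 can be iterated only polylogarithmically often, whereas $|t|$ may range over arbitrarily many orders of magnitude. The next two results remove this obstacle.

Put $j^*=\lceil\log_2(4\sqrt n)\rceil$. Given $\beta>0$ and partitions $\Pi_0,\dots,\Pi_{j^*}$ of the points, call a cell $C$ *dense* for a set $H$ if $\mu(H\mid C)>\beta$. Call $H$ *thin* if, for every $j$, its dense cells in $\Pi_j$ have total mass less than $2^{-j-1}$.

**Theorem 2.** *There is a moderate $\beta$ for which the following holds. Let $X\in\mathbb R^d$, $d\le n$, satisfy $\mu(XX^\top)=I$ and $|X|^2\le2n$. In time $\mathrm{poly}(N)2^{\tilde O(\sqrt n)}$ one can construct partitions $\Pi_j$ of entropy at most $2^{-j}\sqrt n\log(2n)$, and a list of $2^{\tilde O(\sqrt n)}$ subspaces of dimension $\tilde O(\sqrt n)$. For any fixed family of at most $N+1$ sets, with probability at least $1-n^{-2}$, every thin $H$ in the family has a listed subspace $L$ with*
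$$\mu(\langle X,u\rangle^2\mathbf 1_H)\le10^{-5}|u|^2\qquad\text{for all }u\perp L .$$

This conclusion has only constant precision. A short advice string upgrades it to a statement that holds at every scale.

**Proposition 3.** *Let $X_1,\dots,X_m\in\mathbb R^d$, with $m\ge d$ large, and let $L$ be a subspace of dimension $r$. Suppose an unknown set $H\subseteq[m]$ satisfies $\sum_{i\in H}\langle X_i,u\rangle^2\le10^{-4}\sum_i\langle X_i,u\rangle^2$ for all $u\perp L$. Given $(r+1)(\log m)^{O(1)}$ bits of advice, a polynomial-time algorithm finds $A\supseteq H^c$ such that*
$$\sum_{i\in A}X_iX_i^\top\preceq m^{O(\log m)}\sum_{i\notin H}X_iX_i^\top .$$

We apply these results at the threshold where the set of large values of $|t|$ stops being thin. Some partition of entropy $\tilde O(2^{-j}\sqrt n)$ then lets us identify the scale of $t$ on cells of mass $\Omega(2^{-j})$. The entropy spent per unit of mass is $\tilde O(\sqrt n)$ for every $j$.

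**Theorem 4.** *There is a menu such that, for every $\mu$ and $w$, some mixture has error at most $\varepsilon$ and gives expected weight at most $\varepsilon$ to unresolved states.*

### 3.4 Learning guarantee for MOSAIC

**Theorem 5.** *Fix $\varepsilon$ and $k$, and let $\alpha\in(0,1/2)$. There is an algorithm that, for every distribution on $\mathbb R^n\times\{\pm1\}$, returns a classifier of error at most $\mathrm{opt}+\varepsilon$ with probability at least $1-\alpha$. Its sample size, training time and prediction time are at most $2^{\tilde O(\sqrt n)}\,\mathrm{poly}(\log(1/\alpha))$.*

## 4 Applications

The map $x\mapsto(x,|x|^2)$ turns Euclidean balls into halfspaces. Theorem 5 therefore gives the following.

**Corollary 6.** *Boolean functions of $k$ balls in $\mathbb R^n$ can be learned agnostically, under every distribution, within the bounds of Theorem 5.*

Under Massart or Tsybakov noise, the target is the Bayes classifier. Theorem 5 covers these models without any condition on the noise rates.

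**Corollary 7.** *If the Bayes classifier belongs to $\mathcal C_k$, its risk can be attained to within $\varepsilon$ within the same bounds.*

## 5 Conclusion and future research

At fixed accuracy, halfspaces and functions of a fixed number of them can be learned under arbitrary labels in time $2^{\tilde O(\sqrt n)}$. The power of $\log n$ in the exponent depends on $\varepsilon$, and it would be useful to obtain an exponent $\tilde O(\sqrt n)\,\mathrm{poly}(1/\varepsilon)$. We prove no matching lower bound. Any smaller power of $n$ in Theorem 5 would also improve the best known bound for noiseless intersections of two halfspaces.

## A Appendix: Proofs

### A.1 A guided walk

Theorems 1 and 2 use the same random walk on distributions. Let $Y\in\mathbb R^d$, $d\le n$, be a function of the point with $|Y|\le n^2$. Let $t=\langle Y,w\rangle+\text{const}$, with $|w|\le n$ and $\mu(t^2)\le2$. The parameters are $V\in[1,d]$, $\lambda\in[n^{-10},1]$, a moderate $\delta$, and numbers $\Lambda\ge2$ and $S\ge1$ that are at most polylogarithmic.

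For the current distribution $\nu$, put
$$\Sigma=\operatorname{Cov}_\nu Y+n^{-100}I,\quad Z=\Sigma^{-1/2}(Y-\nu(Y)),\quad \hat w=\Sigma^{1/2}w,\quad a=\nu(t),\quad v=|\hat w|^2 .$$
Thus $t-a=\langle Z,\hat w\rangle$, $\operatorname{Cov}Z\preceq I$, and $v=\operatorname{Var}_\nu t+n^{-100}|w|^2$. Let $\mathcal T(u)=\nu(\langle Z,u\rangle ZZ^\top)$.

Call $\nu$ *flat* if $\operatorname{Var}_\nu(Z^\top MZ)\le V\|M\|_F^2$ for all symmetric $M$. An eigenvalue computation checks this. By Cauchy–Schwarz, flatness gives $\|\mathcal T(u)\|_F^2\le V|u|^2$.

Let $P$ be the spectral projector of $\mathcal T(\hat w)$ onto the eigenvalues of modulus above $\Theta=\delta^3/\lambda$. Call a flat $\nu$ *blocked* if $|P\hat w|>\delta$.

**Lemma A.1.** *Suppose $\nu$ is blocked and $v\le\Lambda$. There is a law for $g\in\mathbb R^d$, at relative entropy $\tilde O(1+\lambda^2V)$ from $N(0,I)$, with the following property. For some $\ell=\tilde O(\lambda^2V)$, the span $L$ of the $\ell$ eigenvectors of $\mathcal T(g)$ with largest absolute eigenvalues satisfies $|P_L\hat w|\ge\delta/2$.*

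*Proof.* By symmetry of the tensor, $\|\sum_i\mathcal T(e_i)^2\|=\sup_{|u|=1}\|\mathcal T(u)\|_F^2\le V$. Take $g=\sqrt b\,\hat w+G$, where $G$ is standard Gaussian conditioned on the event in (F2), and $b=C\Lambda V\log n/(\Theta\delta)^2$. The relative entropy is $O(1+b\Lambda)$. Moreover $\mathcal T(g)/\sqrt b=\mathcal T(\hat w)+W$ with $\|W\|\le\Theta\delta/(4\sqrt\Lambda)$.

Let $L$ correspond to the eigenvalues of this matrix of modulus above $\Theta/2$. Weyl's inequality gives $\dim L\le16V\Lambda/\Theta^2$. The matrix $O=(I-P_L)P$ satisfies
$$(\mathcal T(\hat w)+W)O-O\mathcal T(\hat w)=(I-P_L)WP,$$
so $(\Theta-\Theta/2)\|O\|\le\|W\|$. Hence $\delta<|P\hat w|\le|P_L\hat w|+\delta/2$. ∎

All functions below are bounded by a fixed power of $n$. Take $\zeta=n^{-C}$ with $C$ large, $m_0=\lceil d/(V\zeta^2)\rceil$ and $\theta=\lambda/m_0$. The *guided walk* starts from $\mu$ and makes three kinds of steps.

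* **Flattening.** If $\nu$ is not flat, let $f$ be a violating quadratic form, standardized to mean zero and variance one. Replace $\nu$ by $(1+\sigma\zeta f)\nu$, where $\sigma$ is a fair sign.
* **Tilting.** If $\nu$ is flat and not blocked, put $u=\hat w-P\hat w$. Choose $i\in[d]$ uniformly and replace $\nu$ by $(1+\sigma\zeta Z_i)\nu$, where the sign $\sigma$ has mean $s\theta du_i/\zeta$. A *sweep* lasts for $m_0$ tilting steps. The direction $s$ is $+1$ in the first sweep and then alternates.
* **Revealing.** If $\nu$ is blocked, draw $L$ by Lemma A.1. Choose $z$ with $\langle z,\hat w\rangle\ge\delta/3$ from a fixed $(1/n)$-net of the unit sphere of $L$. Condition $\nu$ on $\langle Z,z\rangle$ rounded to a multiple of $1/n$, drawing the value from $\nu$.

A revealing step has $\mathrm{poly}(n)$ outcomes. The rounded variable has variance at most $1+o(1)$ and covariance at least $(1-o(1))\delta/3$ with $t$. Hence $\mathbb E(\Delta a)^2\ge\delta^2/10$ in such a step.

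Flattening and revealing steps have $\mathbb E\Delta\nu=0$. A tilting step has
$$\mathbb E\Delta\nu=s\theta\,(t-a-r)\,\nu,\qquad r=\langle Z,P\hat w\rangle,\quad\nu(r^2)\le\delta^2. \tag{1}$$
Also $|\nu((t-a)^2\langle Z,u\rangle)|=|u^\top\mathcal T(\hat w)u|\le\Theta v$. Let $\tau$ be the running sum of $s\theta$ over tilting steps, so that $0\le\tau\le\lambda$. While $v\le\Lambda$, every step satisfies
$$\mathbb E\Delta a=(v+O(\delta\Lambda))\Delta\tau,\qquad \mathbb E\Delta v\le-\mathbb E(\Delta a)^2+\Theta\Lambda|\Delta\tau|. \tag{2}$$
The last term sums to $\Lambda\delta^3$ over a sweep. Let $\hat a$ be the martingale part of $a$, started at zero, and let $\mathcal I$ be the running sum of $a\,\Delta\tau$.

The *blind walk* does not use $w$. It makes the same flattening steps and uses fair signs in tilting steps. Before each step it stops with probability $n^{-C'}$, where $C'$ is a large constant. At flat distributions it reveals with the same probability, drawing $g$ from $N(0,I)$ and $\ell,z$ uniformly. It also draws $g$ and $\ell$ when it stops.

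**Lemma A.2.** *Stop the guided walk at a stopping time $T$, at the latest when $v>\Lambda$ or after $S$ sweeps. Let $\rho$, the expected number of revealing steps, be at most polylogarithmic. Suppose that*
$$\mathbb P(\sup|\mathcal I|>\sqrt\lambda)+(1+S\delta)\sqrt\lambda\le\kappa\le1,$$
*and put $c=C\kappa^{-1}\big((d/V)(S\Lambda+\log n)+\rho\log n\big)$. Then:*

*(a) $\|\mathbb E\nu_T-\mu\|_1=O(\kappa)$.*

*(b) $\mathbb E\,\nu_T\{\nu_T>e^c\mu\}=O(\kappa)$.*

*(c) The guided walk has relative entropy $\tilde O(1+\lambda^2V)$ from the blind walk, even if it uses Lemma A.1 once more on stopping.*

*Proof.* The quantity $\log\det\Sigma$ stays in an interval of length $O(d\log n)$. In a flattening step the matrix $F=\nu(fZZ^\top)$ has $\|F\|_F^2>V$. The expected change of $\log\det\Sigma$ is then at most $\frac12\log\det(I-\zeta^2F^2)\le-\zeta^2V/2$. By concavity, it is at most zero in a revealing step, and at most $\theta|\operatorname{tr}\mathcal T(u)|\le\theta d\Lambda$ in a tilting step. Therefore
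$$\zeta^2\,\mathbb E\,\#\{\text{flattening and tilting steps}\}=O\big((d/V)(S\Lambda+\log n)\big). \tag{3}$$

The expected length is thus polynomial in $n$. The decisions to stop or reveal contribute $O((1+\rho)\log n)$ to the relative entropy. The biased signs contribute at most $m_0\theta^2d\Lambda/\zeta^2\le\lambda^2V\Lambda$ per sweep. With Lemma A.1 and the size of the net, this proves (c).

For (a) and (b), let $e^{D_i(x)}$ be the product of the factors $1+s\theta(t-a-r)(x)$ over the tilting steps before time $i$. By (1), $M_i(x)=\nu_i(x)e^{-D_i(x)}$ is a bounded martingale. Hence $\mathbb R(x,d\omega)=M_T(x)\mathbb P(d\omega)$ is a probability law on pairs of a point and a path, and its first marginal is $\mu$. Expanding the logarithm gives
$$D=\tau t-\mathcal I-\sum r\,\Delta\tau+O(n^{-100}).$$

Put $A_i(x)=\sum_{l<i}\log\mathbb E[(M_{l+1}/M_l)^2\mid\text{past}]$. Then $\mathbb E_{\mathbb R}[M_Te^{-A_T}/\mu]\le1$. The $\nu_l$-mean of the $l$th summand is $O(\log n)$ for a revealing step and at most $2\zeta^2$ otherwise.

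Call a pair *good* if
$$|t|\le\lambda^{-1/2},\qquad\sup|\mathcal I|\le\sqrt\lambda,\qquad\sum|r\,\Delta\tau|\le\sqrt\lambda,\qquad A_T\le c/2 .$$
The first condition fails with $\mathbb R$-probability at most $2\lambda$. When it holds, $|D_i|\le4\sqrt\lambda$ up to and including the first violation of another condition. On events determined by that time, $\mathbb R$ is therefore at most $e^4\nu_i(x)\mathbb P(d\omega)$.

By Markov's inequality, (1) and (3), the other three conditions fail first with $\mathbb R$-probabilities $O(\kappa)$, $O(S\delta\sqrt\lambda)$ and $O(\kappa)$. On good pairs, the probability laws $\mathbb R$ and $\nu_T(x)\mathbb P(d\omega)$ agree within a factor $e^{\pm4\sqrt\lambda}$. Their total variation distance is thus $O(\kappa)$, which gives (a). Part (b) follows because $\mathbb R(M_T>e^{A_T}\mu/\kappa)\le\kappa$. ∎

In algorithms we cut the blind walk off after $n^{C'+1}$ steps. This discards guided probability at most $1/n$.

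### A.2 Proof of Theorem 1

If $t$ is constant, then $\mu$ is resolved. Otherwise let $Y$ be the centred and whitened point, and let $t$ now denote the standardized linear function, so that $|w|=1$. Discard the set $\{|Y|>n\}$, which has mass at most $1/n$.

A Gaussian law is determined by its moments. So there is $q=q(\varepsilon)$ such that every measure whose moments of orders $0,\dots,q$ are within $1/q$ of those of $N(0,1)$ is within $\varepsilon/5$ of $N(0,1)$ in Kolmogorov distance. Set
$$V=\sqrt d,\quad\xi=\eta/C,\quad\Lambda=1/\xi,\quad\lambda=\xi^2,\quad\delta_1=\lambda^{5q},\quad S=\lceil\Lambda^3/\delta_1^3\rceil,\quad\delta=\delta_1/(100S\Lambda).$$

The walk succeeds and stops if, at the start of a sweep, $\nu$ is resolved for the original linear function or $v\le1/2$. It fails if $v>\Lambda$ or $S$ sweeps have elapsed. A sweep *fluctuates* if, during it, $\hat a$ or $v$ moves more than $\delta_1$ from its starting value, or $v$ exceeds $\Lambda$.

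**Every sweep fluctuates with conditional probability at least $\delta_1$.** Suppose that a sweep starting from $(\nu_0,a_0,v_0)$ does not. Put $W=s(t-a_0)/\sqrt{v_0}$ and $\lambda'=\lambda\sqrt{v_0}$. After $l$ tilting steps put $y=l\theta\sqrt{v_0}$. Let $\pi_y$ be the expected law of $W$ at that time, with paths removed once they fluctuate.

Before a fluctuation, (2) gives $s(a-a_0)=y\sqrt{v_0}+O(\delta_1)$. By (1), each tilting step multiplies $\pi_y$ by $1+(W-y)\Delta y$, up to an error. These errors and the removed paths have total variation $O(\delta_1)$ over the whole sweep.

Let $b=\frac12\log(1/\delta_1)$. On $\{W\le b/\lambda'\}$ the errors are amplified by at most $e^b$. On this set, therefore, $\pi_y=e^{yW-y^2/2}\pi_0$ up to $O(\sqrt{\delta_1})$ in total variation.

Mass on $\{W>b/\lambda'\}$ at a time $y\le\lambda'/2$ grows by a factor $\Omega(e^{b/2})$ by the end of the sweep, after subtracting $O(\delta_1)$. Since it ends at most one, it is $O(\delta_1^{1/4})$. The total mass of $\pi_y$ is $1-O(\delta_1)$, so
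$$\int_{W\le b/\lambda'}e^{yW}d\pi_0=e^{y^2/2}+O(\delta_1^{1/4})\qquad(0\le y\le\lambda'/2).$$

Let $h$ be the largest multiple of $\Delta y$ not exceeding $\lambda'/(2q)$, and use $y=0,h,\dots,qh$. On $\{W\le b/\lambda'\}$, the moments of $(e^{hW}-1)/h$ up to order $q$ match those obtained from a standard Gaussian $W$, with error $O(h^{-q}\delta_1^{1/4})=o(1)$. As $h\to0$, the choice of $q$ shows that $W$ is within $\varepsilon/4$ of $N(0,1)$ in Kolmogorov distance.

Any nondegenerate Gaussian $G$ satisfies $\mathbb P(|G|\le\frac\varepsilon4(\mathbb EG^2)^{1/2})\le\varepsilon/3$. Hence $\nu_0$ is resolved, and the walk would have stopped. This contradiction proves the claim.

**Failure is unlikely.** By (2), adding to $v$ a correction of size at most $S\Lambda\delta^3\le\delta_1/100$ gives a nonnegative supermartingale, and $\mathbb E\sum(\Delta a)^2\le3$. Thus $\rho\le30/\delta^2$ and $\mathbb P(\sup v>\Lambda)=O(\xi)$.

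Apply Kolmogorov's inequality to $\hat a$, and the upcrossing inequality to the supermartingale on a grid of mesh $\delta_1/3$. The expected number of fluctuating sweeps is $O(\Lambda^2/\delta_1^2)$. The expected number of sweeps is then $O(\Lambda^2/\delta_1^3)$, so failure has probability $O(\xi)$.

**The final states average to $\mu$.** Let $\tau'$ denote the value of $\tau$ after a step, which is predictable. Summation by parts and (2) give
$$a=a_0+\hat a+\tau v-\sum\tau'\Delta v+O(\lambda),$$
$$\mathcal I=\tau a-\tfrac12\tau^2v-\sum\tau'\Delta\hat a+\tfrac12\sum\tau'^2\Delta v+O(\lambda),$$
where $a_0$ is now the initial mean. Doob's inequality and (F3) give $\mathbb P(\sup|\mathcal I|>\sqrt\lambda)=O(\xi)$. So Lemma A.2 applies with $\kappa=O(\xi)$ and $c=\tilde O(\sqrt n)$.

**The menu.** Let $\mathbb Q$ be the law of the blind walk. By (F5) there is $B=\tilde O(\sqrt n)$ with $B\ge c$ and $\mathbb P(d\mathbb P/d\mathbb Q>e^B)\le\xi$. List the final states of $m=\lceil e^{5B}\rceil$ independent blind walks. Give a path weight $m^{-1}d\mathbb P/d\mathbb Q$ if it is a success for $w$ and $d\mathbb P/d\mathbb Q\le e^B$. Give it weight zero otherwise.

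The expected mixture is within $O(\xi)$ of $\mu$. The parts of states having density above $e^B$ carry expected weight $O(\xi)$. The density of the remaining parts has standard deviation at most $e^{2B}/\sqrt m$ at each point. The error is therefore $O(\xi)$. Normalizing the weights when their sum exceeds one at most doubles it. ∎

### A.3 Proof of Theorem 2

Fix $j$, and put $V=2^j\sqrt n$ and $\bar h=2^{-j}$, so that $\bar hV=\sqrt n$. For a set $C$, write $\mathbb E_C$ for expectation under $\mu(\cdot\mid C)$, and let $\Gamma_C=\mathbb E_CXX^\top$.

A subset $G$ of a cell $C$ is *productive* if some *witness* $0\preceq M\preceq I$ satisfies
$$\big(\sqrt{\operatorname{tr}M\Gamma_G}-\sqrt{\operatorname{tr}M\Gamma_C}\big)^2\ge V\log\frac e{\mu(G\mid C)} .$$
Splitting $C$ along $G$ raises the entropy of the partition by at most $\mu(G)\log(e/\mu(G\mid C))$. It raises the potential $\sum_C\mu(C)\operatorname{tr}(\Gamma_C\log\Gamma_C)$ by at least $\mu(G)\mathsf D(\Gamma_G\|\Gamma_C)$. By (F4), this is at least $V$ times the rise in entropy.

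The potential starts at zero and never exceeds $n\log(2n)$. Hence every partition obtained by productive splits has entropy at most $n\log(2n)/V$.

Now fix a partition. We say that an object *can be guessed with $b$ bits* if a randomized polynomial-time algorithm outputs, with probability at least $2^{-b}$, **either such an object or a productive set with its witness**. The algorithm knows $\mu$ and the partition, but not $H$ or $w$. Bits add over successive guesses. A polynomially bounded number costs $O(\log n)$ bits at inverse-polynomial accuracy.

For a cell $C$ and $K\ge1/n$, let $F$ be spanned by the eigenvectors of $\Gamma_C$ with eigenvalues in $[K,2K)$. Put
$$Y=\Gamma_C^{-1/2}P_FX,\quad U=V/K,\quad h=\mu(H\mid C),\quad\|w\|_H^2=\mathbb E_C\langle Y,w\rangle^2\mathbf 1_H .$$
For a projector $P$ on $F$ we have $K|PY|^2=X^\top MX$ with $0\preceq M\preceq I$. So $G$ is productive whenever
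$$\big((\mathbb E_G|PY|^2)^{1/2}-(\operatorname{rank}P)^{1/2}\big)^2\ge U\log\frac e{\mu(G\mid C)}. \tag{4}$$

**Lemma A.3.** *For every moderate $\gamma$, the following holds for all sufficiently small moderate $\beta$. Suppose $h\le\beta$, and $w\in F$ is a unit vector with $\|w\|_H\ge\gamma$. Given $C$ and $K$, a unit vector $z\in F$ with $\langle z,w\rangle\ge\gamma^2/16$ can be guessed with $\tilde O(1+hU)$ bits. If also $hU\le\beta$, the output can be required to be a productive set.*

*Proof.* With large constants $C_0\ll C_1\ll C_2$, choose in order
$$\gamma_1=\frac{\gamma}{4\log_2n},\quad\gamma_2=\frac{\gamma_1^2}{C_0\log n},\quad\delta=\gamma_2^2,\quad\gamma_3=\delta^3,\quad\gamma_4=\frac{\gamma_1^2\gamma_3}4,$$
$$V'=(U+1)(\log n)^{C_1},\qquad d_0=(U+1)(\log n)^{C_2}.$$
Choose $\beta$ last.

**Step 1.** Let $E\subseteq F$ be a known subspace of dimension $d\ge d_0$. Let $u\in E$ be a unit vector with $\|u\|_H\ge\gamma_1$. We guess, with $\tilde O(1+hU)$ bits, a subspace $E'\subseteq E$ such that
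$$\dim E'\le\gamma_4d,\qquad|P_{E'}u|^2\ge\gamma_3/2. \tag{5}$$

Let $t$ be the standardization of $\langle Y,u\rangle$ in $C$, and let $\bar u$ be its coefficient vector. The mean of $\langle Y,u\rangle$ has modulus at most one, and $h\le\beta$. Hence $1\le|\bar u|\le2/\gamma_1$ and $\mathbb E_Ct^2\mathbf 1_H\ge\gamma_1^2/4$.

Values $|t|>\gamma_1/(3\sqrt h)$ therefore contribute at least $\gamma_1^2/8$ to $\mathbb E_Ct^2$. After changing the sign of $u$ if necessary, there is $J\ge\gamma_1/(3\sqrt h)$ such that $B=\{J<t\le2J\}$ has conditional mass $p_0\ge\gamma_2/J^2$.

Run one sweep for $P_EY$ from $\mu(\cdot\mid C)$, with parameters $V'$, $\delta$, $\Lambda=2$ and $\lambda=C_0\log(1/\gamma_2)/J$. Stop early if $v>2$, if $|a|>1$, or if $\nu$ is blocked. Every distribution visited has $\nu(t^2)\le4$, and so $\nu(B)\le4/J^2$.

We claim that an early stop has probability at least $\gamma_2/16$. Let $p$ be the expectation of $\nu(B)$ over paths not yet stopped. By (1) and Cauchy–Schwarz, a tilting step increases $p$ by at least
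$$\theta\big((J-1)p-\delta\sqrt p\big)\ge\theta Jp/2\qquad\text{as long as }p\ge p_0/2 .$$
If the claim failed, stopping would remove at most $p_0/4$ in total. Then $p$ would end above $\frac34p_0e^{\lambda J/3}>4/J^2$, which is impossible.

If the walk stops blocked with $v\le2$, take $L$ from Lemma A.1, and put $L'=\Sigma^{-1/2}L$ and $v^*=v-\delta^2/4$. Otherwise put $L'=\{0\}$ and $v^*=v$. In both cases
$$\min_{z\in L'}(\bar u-z)^\top\Sigma(\bar u-z)\le v^*. \tag{6}$$

By (2), $\mathbb Ev_T\le1-\mathbb E\hat a_T^2+3\delta^3$, and $|a|>1$ forces $|\hat a|\ge1/2$. One of the three causes of stopping has probability at least $\gamma_2/48$. In each case
$$\mathbb E\min(v^*,3/2)\le1-\gamma_2\delta^2/192+3\delta^3\le1-2\gamma_3 .$$
Thus $v^*\le1-\gamma_3$ with probability at least $\gamma_3$.

Here $|\mathcal I|\le2\lambda$, and $\lambda$ is as small as we wish if $\beta$ is small. Apply Lemma A.2 with $\kappa=\gamma_3^2/C_0$. With probability at least $\gamma_3/2$, we have $v^*\le1-\gamma_3$, and all but $\gamma_3/8$ of $\nu_T$ has density at most $e^c$. In this bound $c=\tilde O(d/V')$, and the hidden factor depends only on $\gamma$. By (F5), the blind walk achieves this event with probability $2^{-\tilde O(1+hU)}$.

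On this event, let $P$ project onto the eigenvectors of $\Sigma$ with eigenvalues below $1-\gamma_3/2$, and let $\varrho$ be its rank. By (6), the space $E'=L'+\operatorname{range}P$ satisfies the second part of (5). Also $\dim L'=\tilde O(V')\le\gamma_4d/2$. So we are done if $\varrho\le\gamma_4d/2$.

Otherwise let $b=\nu_T(P_EY)$ and $G=\{|P(Y-b)|^2\le(1-\gamma_3/4)\varrho\}$. Markov's inequality gives $\nu_T(G)\ge\gamma_3/4$, and hence $\mu(G\mid C)\ge\gamma_3e^{-c}/8$. Use the projector onto $\operatorname{range}P\cap b^\perp$ in (4). The left side is at least $\gamma_3^2\varrho/256$, and the right side is at most $2Uc$. By the choice of $C_1$, the set $G$ is productive.

**Step 2.** Start with $E=F$. If $\dim E\ge d_0$, put $E''=\{0\}$. While $\|P_Ew-P_{E''}w\|_H\ge\gamma_1$, apply Step 1 to the normalized residual and add $E'$ to $E''$.

Each application lowers the squared length of the residual by at least $\gamma_1^2\gamma_3/2$. So we finish with $\dim E''\le\frac12\dim E$. Replace $E$ by $E''$ and repeat. After at most $\log_2n$ repetitions, $\dim E<d_0$ and $\|P_Ew\|_H\ge\gamma/2$.

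**Step 3.** Put $\ell=C_0d_0\log n$ and $G=\{|P_EY|^2>\ell\}$. If $\mu(G\mid C)\ge n^{-10}$, then $G$ is productive by (4). Otherwise $t=\langle Y,P_Ew\rangle$ satisfies
$$\gamma^2/8\le\mathbb E_Ct^2\mathbf 1_{H\setminus G}\le h\ell .$$
This is impossible if $h\le\beta$ and $hU\le\beta$, which proves the last assertion.

The vector $z_0=\mathbb E_C[t\mathbf 1_{H\setminus G}P_EY]$ has $|z_0|\le1$ and $\langle z_0,w\rangle\ge\gamma^2/8$. Its unbiased estimate from $m$ points of $H\setminus G$ has mean squared error at most $h\ell/m$. So $m=\tilde O(1+hU)$ points give accuracy $\gamma^2/32$ with probability at least $1/2$. The set $H\setminus G$ has conditional mass at least $1/\mathrm{poly}(n)$, so each point and its coefficient cost $O(\log n)$ bits. Normalizing the estimate gives $z$. ∎

In the next two lemmas, $\gamma$ is moderate and $\beta$ is a sufficiently small moderate number. The set $H$ has mass at most $\bar h$ and has no dense cell.

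**Lemma A.4.** *For every unit vector $w$, one can guess with $\tilde O(\sqrt n)$ bits a vector $w_0$ such that $|w-w_0|\le1$ and $\mu(\langle X,w-w_0\rangle^2\mathbf 1_H)\le\gamma$.*

*Proof.* Start from $w_0=0$, and suppose that $r=w-w_0$ violates the second inequality. In each cell, split $X$ into parts $X_K=P_FX$ according to dyadic eigenvalue ranges of $\Gamma_C$. Eigenvalues below $\gamma/4$ contribute at most $\gamma/4$ to the second moment. By the triangle inequality, one of the $O(\log n)$ other ranges satisfies $\mu(\langle X_K,r\rangle^2\mathbf 1_H)\ge\gamma'$, where $\gamma'=\Omega(\gamma/\log^2n)$.

Put $v_C=\mathbb E_C\langle X_K,r\rangle^2$ and $h_C=\mu(H\mid C)$. Their averages over cells are at most $1$ and $\bar h$. Hence the cells with
$$\mathbb E_C\langle X_K,r\rangle^2\mathbf 1_H>\tfrac{\gamma'}4\big(v_C+h_C/\bar h\big)$$
have mass at least $\gamma'/(4n)$. Guess $K$ and such a cell. Apply Lemma A.3 to the normalization of $\Gamma_C^{1/2}P_Fr$, whose squared length is $v_C$.

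We may assume $h_CU>\beta$, since otherwise we obtain a productive set. The guess then costs $\tilde O(h_CU)$ bits. The vector $z'=\Gamma_C^{1/2}z$ has $|z'|^2\le2K$. Adding a guessed multiple of $z'$ to $w_0$ lowers $|r|^2$ by at least
$$\frac{v_C}{K\,\tilde O(1)}\ge\frac{h_CU}{\bar hV\,\tilde O(1)} .$$
Since $|r|^2$ starts at one, all repetitions together cost $\tilde O(\bar hV)$ bits. ∎

**Lemma A.5.** *One can guess with $\tilde O(\sqrt n)$ bits a subspace $L$ of dimension $\tilde O(\sqrt n)$ such that $\mu(\langle X,u\rangle^2\mathbf 1_H)\le\gamma|u|^2$ for all $u\perp L$.*

*Proof.* Put $\gamma_0=(\gamma/200)^3$, and assume $\sqrt\beta\le\gamma_0$. For a unit $w$, take $w_0$ from Lemma A.4 at accuracy $\gamma_0$. Define $G_w$ within each cell by
$$\langle X,w_0\rangle^2>\max\big(\gamma_0/\bar h,\ \beta^{-1/2}\,\mathbb E_C\langle X,w_0\rangle^2\big).$$
This set has mass at most $4\bar h/\gamma_0$, and conditional mass at most $\sqrt\beta$ in every cell. Also $\mu(\langle X,w_0\rangle^2\mathbf 1_{H\setminus G_w})\le\gamma_0+4\sqrt\beta$. Hence $\mu(\langle X,w\rangle^2\mathbf 1_{H\setminus G_w})\le12\gamma_0$.

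Let $Q\succeq0$ have trace one, let $g\sim N(0,Q)$, and take $w=g/|g|$. At each point, $\langle X,g\rangle^2\ge\gamma_0^{2/3}X^\top QX$ except with probability at most $\gamma_0^{1/3}$. Averaging over $g$ shows that some $w$ satisfies
$$\mu(X^\top QX\,\mathbf 1_{H\setminus G_w})\le13\gamma_0^{1/3}. \tag{7}$$

Start with $G=\emptyset$, and put $A=\mu(XX^\top\mathbf 1_{H\setminus G})$ and $p=\lceil\log n\rceil$. While $\|A\|>\gamma/2$, add to $G$ the set given by (7) for $Q=A^p/\operatorname{tr}A^p$. The new matrix satisfies $A'\preceq A$. Jensen's inequality in an eigenbasis of $A'$, followed by (7), gives
$$\operatorname{tr}A'^{\,p+1}\le\operatorname{tr}(A^pA')\le13\gamma_0^{1/3}\operatorname{tr}A^p\le\tfrac12\operatorname{tr}A^{p+1}.$$
The last step uses $\operatorname{tr}A^{p+1}\ge e^{-1}\|A\|\operatorname{tr}A^p$. So there are $O(\log^2n)$ repetitions. At the end $\mu(G)=\tilde O(\bar h)$, and $g_C:=\mu(G\mid C)\le\gamma/8$ in every cell if $\beta$ is small.

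Let $L$ be spanned by the eigenvectors of $\mu(XX^\top\mathbf 1_G)$ with eigenvalues above $\gamma/2$. The required inequality holds on $L^\perp$. If no set $G\cap C$ is productive with witness $P_L$, then
$$\frac\gamma2\dim L\le\sum_C\mu(C)g_C\Big(2\operatorname{tr}P_L\Gamma_C+2V\log\frac e{g_C}\Big)\le\frac\gamma4\dim L+\tilde O(\bar hV),$$
by concavity of $g\log(e/g)$. This bounds $\dim L$. ∎

*Proof of Theorem 2.* Take $\gamma=10^{-5}/(j^*+1)$, and build $\Pi_0,\dots,\Pi_{j^*}$ in order. For each $j$, start from the trivial partition. Run the guess of Lemma A.5, which has some cost $b=\tilde O(\sqrt n)$, a total of $n^22^b$ times. If a productive set appears, split along it and run the guesses again. Otherwise keep the partition and the returned subspaces that obey the dimension bound. There are at most $N$ splits. The final list consists of all sums of one kept subspace for each $j$.

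For $H$ in the family, let $D_j$ be the union of its dense cells in $\Pi_j$, and let $D_{-1}$ be the whole set. Put $H_j=(H\cap D_{j-1})\setminus D_j$. If $H$ is thin, then $\mu(H_j)\le2^{-j}$ and $H_j$ has no dense cell in $\Pi_j$.

The partition $\Pi_{j^*}$ is trivial, because no set is productive when $V>2n$. So $D_{j^*}=\emptyset$ for thin $H$, and the sets $H_j$ cover $H$.

Whenever Lemma A.5 applies, a batch of guesses misses both permitted outcomes with probability at most $e^{-n^2}$. Take a union bound over batches and over the family, defining $H_j$ from the current partition in each batch. Summing the inequalities for the sets $H_j$ completes the proof. ∎

### A.4 Proof of Proposition 3

Start with $A=[m]$. We only ever delete points of $H$. View vectors as functions on $A$, with Euclidean norm $\|\cdot\|$. Let $E_0$ be the space of functions coming from $L^\perp$. Every $f\in E_0$ satisfies $\|f\mathbf 1_H\|^2\le\delta_0\|f\|^2$, where $\delta_0=2\cdot10^{-4}$.

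For a known space $E\supseteq E_0$, let $F$ be the orthogonal complement of $E_0$ in $E$. Let $\ell(i)=\|P_F\mathbf 1_i\|^2$ be the leverage of point $i$, and write $\ell(G)=\sum_{i\in G}\ell(i)$. Put $b_0=2^{-12}$.

**Recovering a sparse function.** This is a variant of iterative hard thresholding [3]. Suppose we know $\hat e$ with $e-\hat e\in E$ and $\|e-\hat e\|\le1$. Suppose also that some $G\subseteq H\cap A$ has $\|e\mathbf 1_{G^c}\|\le\tau$ and $\ell(G)\le b$. We show that $e$ can be found within $10\tau$ using $O(b\log m\log(1/\tau))$ bits of advice, and with no advice if $b\le b_0$.

Assume $\|e-\hat e\|\le\rho$, where $\rho\ge10\tau$. Consider the following convex constraints on $g\in[0,1]^A$:
$$\sum_ig_if(i)^2\le\delta_0\|f\|^2\ \ (f\in E_0),\qquad\sum_ig_i\ell(i)\le b,\qquad\sum_i(1-g_i)\hat e(i)^2\le(1.1\rho)^2 .$$
They are satisfied by $\mathbf 1_G$. Solve them approximately and put $G'=\{g\ge1/2\}$. Then $\mathbf 1_{G'}$ satisfies the first two within a factor of three, and $\|\hat e\mathbf 1_{G'^c}\|\le2\rho$.

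The function $s=e\mathbf 1_{G\cup G'}-\hat e\mathbf 1_{G'}$ is supported on $G\cup G'$ and has norm at most $4\rho$. Moreover
$$e-\hat e=P_{E_0}s+P_Fs-P_E(\hat e\mathbf 1_{G'^c})+P_E(e\mathbf 1_{(G\cup G')^c}).$$
The first term has norm at most $4\rho\sqrt{4\delta_0}\le\rho/8$. The third is known, and the fourth has norm at most $\tau$.

The second term is a combination of the unit vectors $P_F\mathbf 1_i/\sqrt{\ell(i)}$, with coefficients of total modulus at most $8\rho\sqrt b$. Sampling these vectors, as in Maurey's argument [16], approximates it within $\rho/8$ by $O(b)$ signed terms with a common known coefficient. The advice lists those terms. If $b\le b_0$, no term is needed. Updating $\hat e$ halves $\rho$, which proves the assertion.

**Deleting points.** Let $Q=m^{C\log m}$. Let $y$ be a known function, possibly zero. Suppose $e$ is a positive multiple of an element of $y+E$, with $\|e\|=1>Q\|e\mathbf 1_{H^c}\|$. For $1\le i\le O(\log m)$, the sets $G_i=\{|e|>m^{-2i}\}$ are nonempty subsets of $H$.

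Recovery with $G=G_{i+1}$ finds $e$ within $m^{-2i}/4$. Deleting $\{|\hat e|>m^{-2i}/2\}$ then removes all of $G_i$, and removes only points of $H$. There are two cases.

* If $\ell(G_2)\le b_0$, then $\|P_Ee\|\le\sqrt{\delta_0}+\sqrt{b_0}+m^{-3}<1/20$. Let $\hat e$ be the normalized component of $y$ orthogonal to $E$. After multiplying $e$ by a factor in $[1,1.01]$, we have $e-\hat e\in E$. Recovery with $i=1$ then needs no advice.
* Otherwise, since $\ell(A)\le m$, some $i$ with $2\le i\le O(\log m)$ has $\ell(G_{i+1})\le2\ell(G_i)$. Recover $e$ in the space $E+\operatorname{span}(y)$, starting from zero. Enlarging the space adds at most one to the leverage of any set. So this deletion costs $\ell(G_i)(\log m)^{O(1)}$ bits.

**The algorithm.** Start with $E=E_0$, and take the vectors $y$ of a basis of $L$ in turn. Let $e$ minimize $\|e\mathbf 1_{H^c}\|$ over $y+E$. Delete points while $\|e\|>Q\|e\mathbf 1_{H^c}\|$, and then add $y$ to $E$.

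Once $E$ contains all linear functions, continue with $y=0$ as long as some $e\in E$ has $\|e\|>Q\|e\mathbf 1_{H^c}\|$. The final set $A$ satisfies the proposition. There are at most $m+r$ steps, and the advice names the steps that are additions or deletions of the second kind.

To bound the advice, note that every function in $E$ vanishing on $H^c$ also vanishes on $A$, at all times. Let $\Psi\ge0$ be the logarithm of the ratio of the Gram determinants of $E/E_0$ under the quotient norms from $A$ and from $H^c$.

Initially $\Psi=0$. Adding $y$ raises $\Psi$ by at most $2\log Q$, because $\operatorname{dist}_A(y,E)\le Q\operatorname{dist}_{H^c}(y,E)$. Deleting a set $G$ lowers $\Psi$ by at least $\ell(G)$. To see this, use an orthonormal basis of $F$ and the inequality $\log\det(I-M)\le-\operatorname{tr}M$. The total deleted leverage is therefore at most $2r\log Q$. ∎

### A.5 Proof of Theorem 4

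Round $\mu$ to multiples of $1/(nN)$, which incurs error $O(1/n)$, and treat it as a multiset.

**One round.** Apply (F1) repeatedly to split the current cell into pieces. Each piece takes at least a $1/n$ fraction of what remains, so this split has entropy $O(\log n)$. In each piece, rescaling and a linear change of coordinates give an isotropic $X$ with $|X|^2\le2n$. We write $t=\langle X,w\rangle$ and measure masses within the piece.

Apply Theorem 2 to the family of sets $\{|t|>s\}$. Let $t_*$ be the least value of $|t|$ for which $H=\{|t|>t_*\}$ is thin. It exists because the empty set is thin. The set $H^+=\{|t|\ge t_*\}$ is not thin, by minimality and because the whole piece is not thin. So for some $j$, the cells of $\Pi_j$ dense for $H^+$ have mass at least $2^{-j-1}$.

Take the listed subspace $L$ for $H$, and sample $m=n^{10}$ points. With probability at least $0.9$, the empirical second moment matrices of $X$ and $X\mathbf 1_H$ are within $1/n$ of their expectations in operator norm. Proposition 3 then gives a set $A$ with $\sum_At^2\le n^{O(\log n)}t_*^2$.

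The quadratic form $\sum_AXX^\top$ is at least $(m/2)I$ on $L^\perp$. Let $L'$ be the orthogonal complement of $L^\perp$ for this form, so that $\dim L'=\dim L$. Decomposing $w$ along $L'\oplus L^\perp$ gives $z\in L'$ such that, on the whole piece,
$$|t-\langle X,z\rangle|\le R:=n^{O(\log n)}t_* .$$

Draw another $m$ points. Vectors $z'\in L'$ sort them into the three classes $\langle X,z'\rangle<-1$, $|\langle X,z'\rangle|\le1$ and $\langle X,z'\rangle>1$ in $m^{O(\dim L)}$ ways. Enumerate a representative for each way, and consider the one that agrees with $z/R$.

Let $W$ be the set of points for which $P_{L'}X=\sum_ic_iP_{L'}X_i$ with $\sum c_i^2\le1$, the sum being over sampled points of the middle class. On $W$ we have $|t|\le2\sqrt mR$.

The points with $|\langle X,z\rangle|\le R$ that lie outside $W$ have expected mass at most $2n/m$. This follows from exchangeability, since at most $2n$ vectors in any collection have leverage above $1/2$. Combine this with the VC bound for $z'$. With probability at least $0.9$, we obtain $\operatorname{sign}t=\operatorname{sign}\langle X,z'\rangle$ outside $W$, except on a set of mass $n^{-5}$.

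Call a cell of $\Pi_j$ *terminal* if all these constructions succeeded, the cell is dense for $H^+$, and the exceptional set has conditional mass at most $1/n$ in it. On success, terminal cells have mass at least $2^{-j-2}$. Begin a new round in every other cell of $\Pi_j$.

**The cost of all rounds.** Follow a random point. Let the cost of a round be one plus the logarithm of the factor by which the mass of its cell shrinks.

Condition on the piece and on the success of Theorem 2. A round with index $j$ is then terminal with probability at least $2^{-j-3}=\Omega(n^{-1/2})$, and $\Pi_j$ has entropy $\tilde O(2^{-j}\sqrt n)$. The split into pieces and the failure event of Theorem 2 add $O(\log n)$ to the expected cost. Thus the expected cost of a round is at most $\tilde O(\sqrt n)$ times its probability of being terminal. The expected total cost is $\tilde O(\sqrt n)$.

Let $\eta$ be moderate. Except with probability $\eta$, the point reaches a terminal cell of mass at least $e^{-B}$ within $B=\tilde O(\sqrt n)$ rounds.

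The algorithm explores every sequence of at most $B$ indices $j$, retaining the cells of mass at least $e^{-B}$. In each retained cell it tries every listed $L$, every advice string and every $z'$. It lists the restriction to $W$ and the restrictions to the two sign classes outside $W$. These last choices do not affect later rounds, so the list has size $2^{\tilde O(\sqrt n)}$.

**Resolving terminal cells.** Apply Theorem 1 $O(\log^2n)$ times to the part inside $W$, keeping resolved states unchanged. Every state in the resulting mixture is resolved or has variance at most $t_*^2/n$.

By Chebyshev's inequality, an unresolved state of the second kind has $|\nu(t)|<t_*/2$, and therefore $\nu(H^+)\le4/n$. Unresolved parts outside $W$ have conditional mass at most $1/(\varepsilon n)$. On the other hand, $H^+$ has conditional mass above $\beta$ in a terminal cell.

For small $\eta$ we have thus built a menu whose mixture has error $O(\eta\log^2n)$ and gives expected weight at least $\beta/2$ to resolved states. Apply it $O(\beta^{-1}\log(1/\varepsilon))$ times, each time replacing only the unresolved states of the mixture. Since $\beta$ does not depend on $\eta$, a small enough moderate $\eta$ makes the total error at most $\varepsilon$. ∎

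### A.6 Proof of Theorem 5

Fix $f^*=g(\operatorname{sign}t_1,\dots,\operatorname{sign}t_k)$ with error at most $\mathrm{opt}+\varepsilon$.

**Approximation.** Let $\nu$ be resolved for $t$. Apply Jackson's theorem to a ramp function of slope $O(\sqrt n)$, or use a constant if the sign is nearly constant. This gives a polynomial $p$ of degree $D=O(\sqrt n)$ such that $q=\mathbf 1_{\mathrm{core}(\nu)}p(t)$ satisfies $|q|\le1$ and $\nu(|q-\operatorname{sign}t|)\le4\varepsilon$. For an unresolved state put $q=0$.

At level $i$ of Algorithm 1, use the mixture of Theorem 4 for $t_i$. Give each chain the product $\omega$ of its weights. With $g$ extended multilinearly, put
$$\hat f=\sum_{\text{chains}}\omega\,(\nu_k/\mu)\,g(q_1,\dots,q_k)\in\mathcal F .$$
The extension is $1$-Lipschitz in each coordinate on $[-1,1]^k$. The descendants of each $\nu_i$ average to $\nu_i$ with error at most $k\varepsilon$. Hence $\mathbb E\,\mu(|\hat f-f^*|)=O(k^2\varepsilon)$, with an absolute constant.

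**Generalization.** The dimension of $\mathcal F$ is at most some $m=2^{\tilde O(\sqrt n)}$ that does not depend on $N$. Take $N=2m^2$.

As in [12], a uniform threshold in $[-1,1]$ has expected training error at most half the mean of $|f-y|$. The expected training error of Algorithm 1 is therefore at most $\mathrm{opt}+O(k^2\varepsilon)$.

Give all $N$ points labels from the distribution, including the unobserved ones. Condition on the shuffled labelled sample and on $\mathcal F$. The training set is then a uniformly random half, and the query is uniform in the other half. Thresholds of functions in $\mathcal F$ produce at most $N^{O(m)}$ labellings. Hoeffding's inequality for sampling without replacement shows that the expected error at the query exceeds the expected training error by $O(\sqrt{m\log N/N})=o(1)$.

**Confidence.** Fixing the examples and the random choices gives a classifier. By Markov's inequality, its error is at most its expectation plus $\varepsilon$ with probability at least $\varepsilon/2$. Construct $O(\varepsilon^{-1}\log(1/\alpha))$ independent classifiers, and select the best on a fresh validation sample. With probability at least $1-\alpha$, its error is at most $\mathrm{opt}+O(k^2\varepsilon)$. Replacing $\varepsilon$ by $\varepsilon/(Ck^2)$ completes the proof. ∎
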